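\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Nn}{\mathrm{N}(\mathfrak{n})}
\newcommand{\F}{\mathscr{F}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{main}{Theorem}
\newtheorem{question}[main]{Question}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}

\title{Abelian quotients of complex hyperbolic lattices, finiteness properties and totally geodesic submanifolds}
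\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma(\n)<{\rm PU}(m,1)$ be a sufficiently deep principal congruence subgroup of a cocompact arithmetic lattice of the simplest type. We prove that, for $1\le j\le m-1$, the largest $k$ such that $\Gamma(\n)$ maps onto $\Z^k$ with kernel of type $\F_j$ equals $\Nn^{m+1-\lfloor j/2\rfloor}$ up to a bounded factor. For even $j$ we compute it exactly in terms of totally geodesic submanifolds. This replaces the density theorem of Llosa Isenrich and Py by an optimal bound on the codimension of the complement of each BNSR invariant.
\end{abstract}

\section{Introduction}

A group is of type $\F_j$ when some classifying space for it has finitely many cells of dimension at most $j$. For a group $G$ of this type, the BNSR invariant $\Sigma^j(G)$ is an open subset of the sphere $S(G)$ of rays in $H^1(G,\R)$. It records which homomorphisms from $G$ onto free abelian groups have a kernel of type $\F_j$~\cite{bns,br,renz}. We set
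$$r_j(G)=\max\{k \mid G \text{ maps onto } \Z^k \text{ with kernel of type } \F_j\}.$$

Llosa Isenrich and Py~\cite[Th.~1]{lip} showed that $\Sigma^{m-1}(\Gamma)$ is dense in $S(\Gamma)$ when $\Gamma$ is a sufficiently deep cocompact arithmetic lattice of the simplest type in ${\rm PU}(m,1)$. We determine how small the complement of $\Sigma^j$ is, and hence how large $r_j$ is, for principal congruence subgroups and all $j\le m-1$.

Throughout, $m\ge 2$, $F\neq\Q$ is a totally real number field and $E\subset\C$ is a totally imaginary quadratic extension of $F$. We fix a Hermitian space $(V,h)$ over $E$, of signature $(m,1)$ at the given real place of $F$ and positive definite at the others. We also fix an $\OO_E$-lattice $L\subset V$ with $h(L,L)\subset\OO_E$. For a nonzero ideal $\n\subset\OO_F$, of norm $\Nn$, let
$$\Gamma(\n)=\{\gamma\in{\rm SU}(V,h)\mid(\gamma-1)L\subset\n L\}.$$
The cocompact lattices of the simplest type are those commensurable with one of these groups. When $\n\subset(3)$, the group $\Gamma(\n)$ acts freely on the ball $B$ of negative lines in $V\otimes_E\C$. If $\Gamma$ has finite index in it, we write $X_\Gamma=B/\Gamma$.

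An $E$-subspace $U\subset V$ is {\it positive} if $h$ is positive definite on $U\otimes_E\C$. The lines orthogonal to $U$ then form a totally geodesic ball $B_U\subset B$ of complex codimension $\dim U$. The stabilizer $\Gamma_U$ of $U$ in $\Gamma$ acts cocompactly on $B_U$. We put
$$s_c(\Gamma)=\min\big\{{\rm rank}\big(H_1(\Gamma_U,\Q)\to H_1(\Gamma,\Q)\big)\mid U\text{ positive, }\dim U=c\big\}.$$

\begin{main}\label{th:main}
There are a nonzero ideal $\n_0$ and a constant $C$, depending only on $(V,h,L)$, such that the following holds for all nonzero ideals $\n\subset\n_0$ and all $1\le j\le m-1$. Write $e_j=m+1-\lfloor j/2\rfloor$.
\begin{enumerate}
\item Let $\Gamma<\Gamma(\n)$ have finite index. The complement of $\Sigma^j(\Gamma)$ lies in a countable union of rational subspheres of codimension at least $C^{-1}\Nn^{e_j}$. For $1\le k\le C^{-1}\Nn^{e_j}$, every rational point of some nonempty dense open subset of the Grassmannian of $k$-planes of $H^1(\Gamma,\R)$ defines a surjection $\Gamma\to\Z^k$ whose kernel is of type $\F_j$ and not of type ${\rm FP}_m(\Q)$.
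\item The exponent is optimal:
$$C^{-1}\,\Nn^{e_j}\le r_j(\Gamma(\n))\le C\,\Nn^{e_j}.$$
\item If $j=2c$ is even, then $r_j(\Gamma(\n))=s_c(\Gamma(\n))$.
\end{enumerate}
\end{main}

In the degree $j=m-1$ considered in~\cite{lip}, the maximal rank is therefore of order $\Nn^{\lfloor m/2\rfloor+2}$, while $b_1(\Gamma(\n))$ is of order $\Nn^{m+1}$. The third item comes from a description of the largest part of the complement of $\Sigma^{2c}$.

\begin{main}\label{th:even}
Let $\n\subset\n_0$, let $\Gamma<\Gamma(\n)$ have finite index and let $2\le 2c\le m-1$. If a nonzero character $\chi:\Gamma\to\R$ vanishes on $\Gamma_U$ for some positive subspace $U$ of dimension $c$, then $[\chi]\notin\Sigma^{2c}(\Gamma)$. The converse holds outside a countable union of rational subspheres of codimension at least $C^{-1}\Nn^{m+2-c}$.
\end{main}

\begin{cor}\label{cor:lengths}
If $\n\subset\n_0$ and $2\le 2c\le m$, then $\Gamma(\n)$ maps onto $\Z$ with kernel of type $\F_{2c-1}$ but not of type $\F_{2c}$. In particular, when $m\ge3$, no finite index subgroup $\Gamma$ of $\Gamma(\n)$ has a finitely presented commutator subgroup, and $\Sigma^{m-1}(\Gamma)$ is never the whole sphere.
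\end{cor}

Let us place these statements among earlier results. Kazhdan~\cite{kazhdan} proved that deep congruence lattices of the simplest type have positive first Betti number. Stover~\cite{stover} found homomorphisms from them onto $\Z$ with finitely generated kernel, and Delzant~\cite{delzant} described $\Sigma^1$ for all K\"ahler groups. After~\cite{lip}, Llosa Isenrich and Py obtained kernels of type $\F_{m-1}$ for maps onto $\Z^2$, that is, the bound $r_{m-1}\ge2$~\cite[Th.~1.2]{lip2}. For other hyperbolic groups, Kropholler and Llosa Isenrich~\cite{kli} constructed maps onto $\Z^k$, for every $k\ge 2$, with kernel of type $\F_2$ and not $\F_3$. In the opposite direction, the $m$-th $\ell^2$-Betti number of $\Gamma$ is nonzero. By a theorem of L\"uck, no kernel of a surjection $\Gamma\to\Z^k$ with $k\ge1$ is then of type ${\rm FP}_m(\Q)$; see~\cite[Prop.~14 and Cor.~15]{limp}. So Theorem~\ref{th:main} covers all the degrees $j\ge1$ in which $r_j$ is nonzero.

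We turn to the two geometric results on which the proof rests. The first is a Lefschetz theorem. In~\cite[Th.~6]{lip}, which builds on Simpson's work~\cite{simpson}, the map $\psi$ below is required to be finite. To reach the optimal exponent we need to allow it to contract subvarieties.

\begin{main}\label{th:lefschetz}
Let $X$ be a closed aspherical K\"ahler manifold of dimension $m$ and let $\psi:X\to A$ be a holomorphic map to a complex torus. Suppose that $\psi$ is an immersion outside an analytic subset of codimension at least $c\ge1$. Let $a$ be a holomorphic $1$-form on $A$ which vanishes on no subtorus of positive dimension, and let $1\le j\le m-1$. Then $[\re\psi^*a]\in\Sigma^j(\pi_1(X))$ in each of the following cases:
\begin{enumerate}
\item $j\le 2c-1$;
\item $j=2c$ and $\psi$ is constant on no irreducible subvariety of codimension $c$.
\end{enumerate}
\end{main}

The second result is the main new ingredient. Eyssidieux~\cite{eyssidieux} showed that the holomorphic $1$-forms generate the cotangent bundle of $X_\Gamma$ when $\Gamma$ is deep enough; see also~\cite[\S3.1]{lip}. We show how many forms can be discarded before generation fails along a subvariety. The bound is uniform over all subvarieties, whatever their degree.

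\begin{main}\label{th:generation}
There are a nonzero ideal $\n_0$ and a constant $C_1$ with the following property. Let $\n\subset\n_0$, let $\Gamma<\Gamma(\n)$ have finite index and let $Y\subset X_\Gamma$ be an irreducible subvariety of dimension at least $2$. Let $\Omega\subset H^0(X_\Gamma,\Omega^1)$ be a subspace which generates $T^*_wX_\Gamma$ at no point $w\in Y$. Then there is a positive subspace $U$, possibly zero, such that $Y$ lies in the image of $B_U$ and
$${\rm codim}\,\Omega\ge C_1^{-1}\,\Nn^{m+1-\dim U}.$$
\end{main}

The proof uses Kazhdan's theta forms. Their correlations are bounded by a Gaussian sum over a lattice, and we estimate the mean of this sum on $Y$ through a differential inequality. This strategy is modelled on the integral inequalities of Eskin, Margulis and Mozes~\cite{emm}. Our auxiliary function is built from Kudla's Green function~\cite{kudla}.

The upper bound in Theorem~\ref{th:main}(2), and through it Theorem~\ref{th:main}(3) and Corollary~\ref{cor:lengths}, also uses Liu's description of the first cohomology of unitary Shimura varieties~\cite{liu}. That description relies on the classification of automorphic representations of unitary groups. Our other results do not depend on it.

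For odd $j$ we obtain only the order of magnitude of $r_j$. For $j=1$, Delzant's theorem shows that the exact value depends on the fibrations of $X_{\Gamma(\n)}$ over curves. We leave the following open.

\begin{question}
Let $3\le 2c+1\le m-1$. Is $r_{2c+1}(\Gamma(\n))=s_c(\Gamma(\n))$ for all deep enough $\n$?
\end{question}

Section~\ref{sec:top} contains the topological arguments, namely the proofs of Theorem~\ref{th:lefschetz} and of the first half of Theorem~\ref{th:even}. In Section~\ref{sec:arith} we prove Theorem~\ref{th:generation}, bound the first Betti number, and deduce the remaining statements.

\section{Lefschetz theory and the BNSR invariants}\label{sec:top}

\subsection{A criterion for membership in $\Sigma^j$}

Let $X$ be a closed aspherical manifold with a smooth triangulation, with fundamental group $G$ and universal cover $\widehat X$. Represent a nonzero class $\chi\in H^1(X,\R)$ by a closed $1$-form, let $f:\widehat X\to\R$ be a primitive of its lift, and put $\widehat X_d=\{f\ge d\}$. By definition, $[\chi]\in\Sigma^j(G)$ if there is $r\ge0$ such that every sphere of dimension at most $j-1$ in $\widehat X_d$ bounds a disc in $\widehat X_{d-r}$. Using deck transformations, one can take $r$ independent of $d$. We shall use the following result of Renz~\cite{renz}; see also~\cite{br}.

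\begin{main}\label{th:renz}
The set $\Sigma^j(G)$ is open. The kernel of a surjection $G\to\Z^k$ is of type $\F_j$ if and only if all nonzero characters factoring through it define points of $\Sigma^j(G)$.
\end{main}

\begin{cor}\label{cor:baire}
Let $1\le k\le b_1(G)$. Suppose that the complement of $\Sigma^j(G)$ lies in a countable union of subspheres of codimension at least $k$. Then the $k$-planes whose sphere lies in $\Sigma^j(G)$ form a dense open subset of the Grassmannian, and $r_j(G)\ge k$.
\end{cor}

\pf The $k$-planes meeting a given subspace of codimension at least $k$ only in $0$ form a dense open set, so density follows from Baire's theorem. Openness follows from that of $\Sigma^j(G)$. The set therefore contains rational planes, to which Theorem~\ref{th:renz} applies.\epf

A {\it deformation} of the skeleton $X^{(j)}$ is a homotopy starting at the inclusion $X^{(j)}\to X$. Its {\it gain} at $x\in X^{(j)}$ is the increase of $f$ along a lift of the path followed by $x$. The next lemma is a form of the $\Sigma$-criterion of~\cite{br,renz}.

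\begin{lemma}\label{lem:criterion}
One has $[\chi]\in\Sigma^j(G)$ if and only if, for every $M$, some deformation of $X^{(j)}$ has gain at least $M$ everywhere.
\end{lemma}

\pf Let $C$ bound the oscillation of $f$ on simplices. Suppose that $[\chi]\in\Sigma^j(G)$. Send the vertices of $\widehat X$ equivariantly to points where $f$ is much larger. Extend this map equivariantly over the skeleta up to dimension $j$, filling one simplex in each orbit. Each step lowers the minimal increase of $f$ by at most $r+C$. Since $\widehat X$ is contractible, the resulting map is equivariantly homotopic to the inclusion.

Conversely, take $M=C+1$. Simplicial approximation gives an equivariant self-map $\phi$ of $\widehat X^{(j)}$ with $f\circ\phi\ge f+1$, equivariantly homotopic to the inclusion in $\widehat X$. Along this homotopy $f$ varies by at most some $C'$. A sphere of dimension at most $j-1$ in $\widehat X_d$ is homotopic in $\widehat X_{d-C}$ to a sphere $\xi$ in $\widehat X^{(j)}$, and $\xi$ bounds a disc in $\widehat X^{(j)}$. For large $l$, the image of this disc under $\phi^l$ lies in $\widehat X_d$. Moreover $\xi$ is homotopic to $\phi^l\circ\xi$ in $\widehat X_{d-C-C'}$. So we can take $r=C+C'$.\epf

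\subsection{Maps to tori with large fibers}

In this section we prove Theorem~\ref{th:lefschetz}. The statement is in the spirit of the Lefschetz theorems with large fibers of Goresky and MacPherson~\cite{gm}. Our proof uses the index estimate of Andreotti and Frankel~\cite{af}.

Let $\alpha=\psi^*a$ and let $R$ be the set where $\psi$ is not an immersion. The analytic set $S=\psi^{-1}(\psi(R))$ has codimension at least $c$, because $\psi$ is locally injective on $S-R$. Put $X^\circ=X-S$. As in~\cite{simpson,lip}, we use the following observation:
\begin{equation}\label{eq:subtorus}
\text{$a$ vanishes on no irreducible subvariety of $A$ of positive dimension.}
\end{equation}
Indeed, it would otherwise vanish on the subtorus generated by the differences of points of that subvariety. In particular $\alpha\ne0$.

\begin{lemma}\label{lem:flow}
There exist a smooth function $\sigma:X^\circ\to\R$ which is bounded above, a complete flow on $X^\circ$, and a finite union $Z\subset X^\circ$ of immersed submanifolds of real dimension at most $m$, with the following property. The integral of $\re\alpha+d\sigma$ along the orbit of $x$, from time $0$ to time $T$, is nondecreasing in $T$, and it tends to $+\infty$ if $x\notin Z$.
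\end{lemma}

\pf Let $\mathscr I$ be the ideal sheaf of $\psi(R)$ in $A$. By Hironaka's theorem there is a smooth modification $X'\to X$, an isomorphism over $X^\circ$, on which $\mathscr I$ becomes the ideal of a divisor whose support $D=X'-X^\circ$ has simple normal crossings. We keep the names $\psi$ and $\alpha$ on $X'$. Let $\mathscr V=T_{X'}(-\log D)$. In coordinates where $D=\{z_1\cdots z_l=0\}$, this bundle has the frame $z_1\partial_1,\dots,z_l\partial_l,\partial_{l+1},\dots,\partial_m$.

Let $Z_0$ be the zero set of $\alpha$ as a section of $\mathscr V^*$. At a point of $Z_0$, the form $\alpha$ vanishes on the tangent space to the stratum of $(X',D)$ through that point. Each irreducible component of $Z_0$ has a dense open subset contained in a single stratum, so $\alpha$ restricts to zero on it. By~\eqref{eq:subtorus}, the set $P=\psi(Z_0)$ is finite.

Using a partition of unity on $A$, glue the functions $\sum_i|g_i|^2$, where $(g_i)$ are local generators of $\mathscr I$. We use a single chart near each point of $P$. After multiplying by a positive function, we obtain a function $s$ equal to $e^{|\zeta|^2}\sum_i|g_i|^2$ near each point of $P$, where $\zeta$ denotes local coordinates. Put $\sigma_0=\log s\circ\psi$. This function is bounded above. Since $\psi$ is an immersion on $X^\circ$, it is strictly plurisubharmonic on $O\cap X^\circ$ for some neighborhood $O$ of $Z_0$. Near a point of $D$ we have
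$$\sigma_0=\sum_{i\le l}n_i\log|z_i|^2+(\text{smooth}),\qquad n_i>0.$$
Hence $d\sigma_0$ extends to a smooth section of the real dual of $\mathscr V$ over $X'$.

Let $u=\re\alpha+\delta\,d\sigma_0$. By compactness, $u$ has no zero outside $O$ if $\delta>0$ is small. It has no zero on $D$ either: along $\{z_i=0\}$ its value on $z_i\partial_i+\bar z_i\bar\partial_i$ is $2\delta n_i$. So its zeros form a compact subset of $O\cap X^\circ$, where its local primitives are strictly plurisubharmonic. Add to $\delta\sigma_0$ a $C^2$-small function with compact support in $O\cap X^\circ$, chosen so that the zeros of $u$ become nondegenerate, and call the result $\sigma$. By plurisubharmonicity these zeros have index at most $m$.

Choose a metric on $\mathscr V$ which is Euclidean in Morse charts at the zeros. The gradient of $u$ is a smooth vector field on $X'$ tangent to each component of $D$, so its flow is complete and preserves $X^\circ$. Along an orbit the integral of $u$ equals $\int|u|^2dt$. If this integral stays bounded, then $|u|^2$ tends to $0$, as its derivative is bounded. The orbit then converges to a zero of $u$. We take for $Z$ the union of the stable manifolds of the zeros. Their dimensions are the indices.\epf

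\noindent{\it Proof of Theorem~\ref{th:lefschetz}.} Let $f$ be a primitive of the lift of $\re\alpha$. We fix $M$ and check the condition of Lemma~\ref{lem:criterion}.

Suppose that $j\le2c-1$. As $j+m<2m$, a small deformation moves $X^{(j)}$ off both $S$ and $Z$. We then apply the flow. By Dini's theorem, the integral of $\re\alpha+d\sigma$ tends to $+\infty$ uniformly on the deformed skeleton. The function $\sigma$ is bounded below on that compact set and bounded above on $X^\circ$. So the gain tends uniformly to $+\infty$.

Suppose now that we are in the second case. Let $S_0$ be the set of points at which $S$ is smooth of codimension exactly $c$. After a small deformation, $X^{(j)}$ meets $S$ only at finitely many points $x_i$, interior to $j$-simplices, at which it is transverse to $S_0$. By the hypothesis and~\eqref{eq:subtorus}, $\alpha$ is nonzero on a resolution of each component of $S$ of codimension $c$. By the maximum principle, $\re\alpha$ is not exact on this resolution. Loops can be moved off proper analytic subsets, so there is a loop $\ell_i$ in $S_0$, based at the image of $x_i$, with $\int_{\ell_i}\re\alpha>0$.

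Fix a Riemannian metric, and a radius so small that the closed discs of that radius normal to $S_0$ along the $\ell_i$ meet $S$ only at their centers. We may assume that disjoint discs $\Delta_i\subset X^{(j)}$ centered at the $x_i$ are mapped linearly onto such normal discs. Move each of them $l$ times around $\ell_i$ by parallel transport. The boundary spheres stay in $X^\circ$. By the homotopy extension property, the motion extends to the rest of $X^{(j)}$ within $X^\circ$. At the end, each $\Delta_i$ is back in its initial position, up to a rotation. The gain on $\Delta_i$ tends uniformly to $+\infty$ with $l$, whereas $\sigma$ has a lower bound independent of $l$ on the image of $\Delta_i-\frac12\Delta_i$. We fix $l$ so large that the gain exceeds $M$ on $\Delta_i$ and exceeds $M+\sup\sigma-\sigma$ on the closure of $\Delta_i-\frac12\Delta_i$.

A further small deformation moves the skeleton off $Z$. It preserves these inequalities, and keeps the closure of the complement of the $\frac12\Delta_i$ inside $X^\circ$. Finally we apply the flow for a time which depends continuously on the point, and which equals $0$ on the $\frac12\Delta_i$ and $T$ outside the $\Delta_i$. Since $f+\sigma$ does not decrease along the flow, the gain on the $\Delta_i$ stays above $M$. Outside the $\Delta_i$ it exceeds $M$ for large $T$, as in the first case.\epf

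\subsection{An obstruction from totally geodesic submanifolds}

\begin{prop}\label{prop:obstruction}
Let $\Gamma<\Gamma(3)$ have finite index and let $U$ be a positive subspace of dimension $c$, with $2\le2c\le m$. If a nonzero character $\chi$ vanishes on $\Gamma_U$, then $[\chi]\notin\Sigma^{2c}(\Gamma)$. Consequently $r_{2c}(\Gamma)\le s_c(\Gamma)$.
\end{prop}

\pf The primitive $f$ descends to the manifold $B/\Gamma_U$, which contains the compact complex submanifold $D=B_U/\Gamma_U$. The normal bundle of $D$ is ${\rm Hom}(\mathscr L,U\otimes_E\C)$, where $\mathscr L$ is the tautological line bundle and the second factor is flat. Its real Euler class is therefore $(-c_1(\mathscr L))^c$. Now $c_1(\mathscr L)$ is a nonzero multiple of the K\"ahler class and $c\le\dim D$, so the Euler class is nonzero. Hence some $2c$-cycle of $D$ has nonzero intersection number with $D$ in $B/\Gamma_U$.

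If $[\chi]$ were in $\Sigma^{2c}(\Gamma)$, we could lift the deformations of Lemma~\ref{lem:criterion} to $B/\Gamma_U$. Our cycle would then be homologous to a cycle in $\{f>\max_Df\}$, which is disjoint from $D$. This is a contradiction.

For the last assertion, a subspace of $H^1(\Gamma,\R)$ of dimension greater than $s_c(\Gamma)$ contains a nonzero class vanishing on some $\Gamma_U$ with $\dim U=c$. We conclude by Theorem~\ref{th:renz}.\epf

\section{Congruence lattices and their holomorphic $1$-forms}\label{sec:arith}

From now on $n=m+1$ and $d=[F:\Q]$. The constants implied by $\ll$, $\gg$ and $\asymp$ depend only on $(V,h,L)$. For a finite place $v$ of $F$, with prime ideal $\p$, we write $K_v(\n)<{\rm SU}(V_v)$ for the group of elements $g$ such that $(g-1)L_v\subset\n L_v$.

\subsection{Theta forms and their correlations}

Choose embeddings $\tau_1,\dots,\tau_d$ of $E$ above the real places of $F$, with $\tau_1$ the given one, and write $V\otimes_\Q\R=V_1\oplus\dots\oplus V_d$. Fix a nonzero $e_0\in2\OO_E$ with $\bar e_0=-e_0$; its sign is chosen below. Given a totally positive $t\in\OO_F$, we put
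$$e=te_0,\qquad q={\rm N}_{F/\Q}(t),\qquad[x,y]=\Tr_{E/\Q}\big(e\,h(x,y)\big),\qquad(x,y)_i=2|\tau_i(e)|\,\tau_i(h(x,y)).$$
The form $[\cdot,\cdot]$ is symplectic, takes even values on $L$, and equals $\sum_i\pm{\rm Im}(\cdot,\cdot)_i$. We represent a point of $B$ by $w\in V_1$ with $(w,w)_1=-1$. A tangent vector at $w$ is then represented by $v\in w^\perp$, with squared length $(v,v)_1$. The point $w$ defines a Hermitian norm on $V\otimes_\Q\R$:
$$\|x\|_w^2=\sum_i(x,x)_i+2|(x,w)_1|^2\ \ge\ \sum_i|(x,x)_i|.$$

Let $L^\vee=\{x\in V\mid[x,L]\subset\Z\}$. The lattice $tL^\vee$ does not depend on $t$, and $h(x,x)\ne0$ for nonzero $x\in V$. The arithmetic-geometric mean inequality therefore gives, uniformly in $w$,
\begin{equation}\label{eq:separation}
\|x\|_w^2\gg q^{1/d}\ \text{ on }L-\{0\},\qquad\|x\|_w^2\gg q^{-1/d}\ \text{ on }L^\vee-\{0\}.
\end{equation}
Moreover $N:=[L^\vee:L]^{1/2}\asymp q^{m+1}$.

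We recall the standard facts on the Weil representation that we need~\cite{weil,mvw,gr}. Let $W$ be the Schr\"odinger representation of $V\otimes_\Q\R$ on its Schwartz space $\mathscr S$, so that $W(x)W(y)=e^{i\pi[x,y]}W(x+y)$. The group $\prod_i{\rm SU}(V_i)$ acts on $\mathscr S$ by a unitary representation $\omega$ with $\omega(g)W(x)\omega(g)^{-1}=W(gx)$. At each finite place there are analogous smooth representations $W_v$ and $\omega_v$. The restricted tensor product of all of them carries the theta functional $\Theta$, which is invariant under $V$ and under ${\rm SU}(V,h)$.

Let $\mathscr T_v$ be the space of vectors fixed by $W_v(L_v)$. It is nonzero, finite dimensional and irreducible under $W_v(L_v^\vee)$. Let $\mathscr T$ be the space of continuous linear forms on $\mathscr S$ invariant under $W(L)$. It has dimension $N$ and consists of the forms $\Theta(\cdot\otimes\xi)$ with $\xi\in\bigotimes_v\mathscr T_v$.

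\begin{lemma}\label{lem:level}
There is an integer $l_0\ge1$, independent of $t$, such that $\Gamma(l_0t)$ acts trivially on $L^\vee/L$ and on $\mathscr T$.
\end{lemma}

\pf Choose $l$, independent of $t$, with $ltL^\vee\subset2L$. If $g\in K_v(lt)$, then $(g-1)L_v^\vee\subset2L_v$. So $W_v(gx)=W_v(x)$ on $\mathscr T_v$ for all $x\in L_v^\vee$. By Schur's lemma, $K_v(lt)$ acts on $\mathscr T_v$ by a smooth character $\chi_v$, which is invariant under conjugation by $K_v(1)$.

For $v$ outside a fixed finite set, the quotients $K_v(\p^k)/K_v(\p^{k+1})$ are the finite group ${\rm SL}_n$ or ${\rm SU}_n$ for $k=0$ and its Lie algebra for $k\ge1$. After enlarging the finite set, none of them has a nontrivial character invariant under conjugation. Hence $\chi_v=1$ for these $v$.

At each remaining place write $t=t_0s^2$, with $s$ integral and $t_0$ in a fixed finite set of integers of $F_v$. Multiplication by $s$ identifies the representations attached to $t$ with those attached to $t_0$, and it identifies $\mathscr T_v$ with the space of vectors fixed by $sL_v$. This space contains the nonzero space of vectors fixed by $L_v$, on which an open subgroup depending only on $t_0$ acts trivially. So $\chi_v$ is trivial on $K_v(l_0t)$ for a fixed multiple $l_0$ of $l$. The invariance of $\Theta$ now gives the lemma.\epf

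We take $l_0$ divisible by $3$. Next we recall Kazhdan's construction of holomorphic $1$-forms~\cite{kazhdan}, \cite[Ch.~VIII]{bw}. Fix $o\in B$ and use the Fock model attached to $o$~\cite{folland}. It has variables $u_1,\dots,u_m$ for $o^\perp\subset V_1$, a variable $u_0$ for the line $o$, and further variables for $V_2,\dots,V_d$. The subspaces $\p^+=T_o^{1,0}B$ and $\p^-=T_o^{0,1}B$ of the complexified Lie algebra act, in some order, through the multiplications by the $u_0u_i$ and through the operators $\partial_0\partial_i$. We choose the sign of $e_0$ so that $\p^+$ acts by multiplications.

An element $(k,\kappa)$ of the stabilizer ${\rm S}({\rm U}(m)\times{\rm U}(1))$ of $o$ acts on the span of $u_1,\dots,u_m$ by $k\kappa^{-1}$, where $\kappa^{-1}=(\det k\cdot\kappa^{-1})^{1/2}$ is the metaplectic factor. This is the isotropy representation on $T_oB$. The same span is fixed by ${\rm SU}(V_i)$ for $i\ge2$ and is annihilated by $\p^-$. We thus obtain an equivariant map $v\mapsto\varphi_v$ from $TB$ to $\mathscr S$, which is a linear isometry on each fiber. Annihilation by $\p^-$ means that $v\mapsto\theta(\varphi_v)$ is a holomorphic $1$-form on $B$ for every continuous linear form $\theta$ on $\mathscr S$. For a unit vector $v\in T_wB$, the function $\varphi_v$ is a Hermite function of degree one, so~\cite[\S1.9]{folland}
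\begin{equation}\label{eq:hermite}
|\langle W(x)\varphi_v,\varphi_v\rangle|\le(1+\pi\|x\|_w^2)\,e^{-\pi\|x\|_w^2/2}\ll e^{-\|x\|_w^2}.
\end{equation}

Define a Hermitian form on $\mathscr S$ by
$$\K(\varphi,\varphi')=\sum_{x\in L}\langle W(x)\varphi,\varphi'\rangle.$$
It is positive semidefinite, since $x\mapsto\langle W(x)\varphi,\varphi\rangle$ is a summable function of positive type on $L$. We write $\K(v,v')$ for $\K(\varphi_v,\varphi_{v'})$. Each linear form $\K(\cdot,\varphi')$ belongs to $\mathscr T$. By Lemma~\ref{lem:level}, $v\mapsto\K(v,v')$ is thus a holomorphic $1$-form on $X_{\Gamma(l_0t)}$ for every $v'\in TB$.

To estimate $\K$ we introduce the $\OO_E$-lattice
$$\Lambda=\{(x,x')\in L^\vee\times L^\vee\mid x-x'\in L\}.$$
For $z,w\in B$ and $\lambda=(x,x')$ we write $\|\lambda\|^2=\|x\|_z^2+\|x'\|_w^2$, and for $T>0$ we put
$$\Phi_T(z,w)=\sum_{\lambda\in\Lambda}e^{-\pi T\|\lambda\|^2}.$$
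This function is invariant under $\Gamma(l_0t)$ in each variable.

\begin{prop}\label{prop:kernel}
If $q$ is large enough, all unit vectors $v\in T_zB$ and $v'\in T_wB$ satisfy
$$\tfrac12\le\K(v,v)\le2,\qquad|\K(v,v')|^2\ll q^{-(m+1)}\,\Phi_{1/\pi}(z,w).$$
\end{prop}

\pf By~\eqref{eq:separation} and~\eqref{eq:hermite}, the contribution to $\K(v,v)$ of the terms $x\neq0$ tends to $0$ as $q\to\infty$. This gives the first estimate.

Let $\mathscr H$ be the quotient of $\mathscr S$ by the kernel of $\K$. It is a nonzero Hilbert space of dimension at most $\dim\mathscr T=N$. For $x\in L^\vee$, the operator $W(x)$ commutes with $W(L)$ and so acts unitarily on $\mathscr H$. If $x\notin L$ its trace is zero, because conjugation by a suitable $W(y)$, $y\in L^\vee$, multiplies it by a scalar different from $1$. Hence, as $x$ runs through representatives of $L^\vee/L$, we obtain $N^2$ pairwise orthogonal elements of ${\rm End}(\mathscr H)$. So $\dim\mathscr H=N$, and these elements form an orthogonal basis. Parseval's formula for the rank one operators attached to $\varphi=\varphi_v$ and $\varphi'=\varphi_{v'}$ reads
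$$|\K(\varphi,\varphi')|^2=\frac1N\sum_{x\in L^\vee/L}\K(W(x)\varphi,\varphi)\,\overline{\K(W(x)\varphi',\varphi')}.$$
By~\eqref{eq:hermite} we have $|\K(W(x)\varphi,\varphi)|\ll\sum_{y\in x+L}e^{-\|y\|_z^2}$, and similarly for $\varphi'$. The second estimate follows.\epf

\subsection{Averages along subvarieties}

We begin with a lemma on Gaussian sums. Its first item, and the inequality $\delta\ge0$ in the second, are due to Banaszczyk~\cite{banaszczyk}.

\begin{lemma}\label{lem:gauss}
Let $\Lambda'$ be a lattice in a Hermitian space of real dimension at most $D$. Let $\E$ denote the expectation for the probability measure on $\Lambda'$ proportional to $e^{-\pi|\lambda|^2}$, and put $\ell_a(\lambda)=\sqrt\pi\langle\lambda,a\rangle$.
\begin{enumerate}
\item For $0<s\le1$ one has $\sum e^{-\pi s|\lambda|^2}\le s^{-D/2}\sum e^{-\pi|\lambda|^2}$. In particular $\E\,e^{\pi|\lambda|^2/2}\le2^{D/2}$.
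\item If $|a|,|b|\le1$, then $\delta:=1-\E|\ell_b|^2\ge0$ and
$$\E|\ell_a\ell_b|^2\le\E|\ell_a|^2+|\langle a,b\rangle|^2+C_0\sqrt\delta,$$
where $C_0\ge1$ depends only on $D$.
\end{enumerate}
\end{lemma}

\pf Poisson's formula shows that $s^{D/2}\sum e^{-\pi s|\lambda|^2}$ is nondecreasing in $s$. This gives the first item.

Let $\E^*$ be the analogous expectation on the dual lattice. For a polynomial $p$, write the Fourier transform of $p\,e^{-\pi|\cdot|^2}$ as $\widehat p\,e^{-\pi|\cdot|^2}$. Poisson's formula gives $\E p=\E^*\widehat p$. For $p=|\ell_a|^2$ one finds $\widehat p=|a|^2-|\ell_a|^2$. Therefore
$$0\le\E^*|\ell_b|^2=|b|^2-\E|\ell_b|^2\le\delta.$$
For $p=|\ell_a\ell_b|^2$ one finds
$$\widehat p=(|a|^2-|\ell_a|^2)(|b|^2-|\ell_b|^2)+|\langle a,b\rangle|^2-2\re\big(\langle a,b\rangle\,\ell_a\overline{\ell_b}\big).$$
The terms not involving $\ell_b$ contribute $|b|^2\,\E|\ell_a|^2+|\langle a,b\rangle|^2$ to $\E^*\widehat p$. The moments of $\E^*$ are bounded by the first item, so the other terms contribute $O(\sqrt\delta)$ by the Cauchy--Schwarz inequality.\epf

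Let $\Gamma<\Gamma(l_0t)$ have finite index and let $Y\subset X_\Gamma$ be an irreducible subvariety of dimension $y\ge2$. Choose a resolution $Y'\to Y$ and a lift $\nu:\widehat{Y'}\to B$ to the universal cover of $Y'$. Let $U$ be the set of $x\in V$ which are orthogonal to all points of $\nu(\widehat{Y'})$. It is a positive subspace, invariant under the image of $\pi_1(Y')$, and $Y$ lies in the image of $B_U$.

\begin{prop}\label{prop:mean}
For every $z\in B$, the mean of $\Phi_{1/\pi}(z,\cdot)$ over $Y$ is $\ll q^{\dim U}$.
\end{prop}

\pf By Lemma~\ref{lem:gauss}(1), it suffices to bound the mean of $\Phi=\Phi_T(z,\cdot)$ for one $T\ge1$ depending only on $(V,h,L)$. We choose $T$ in Step~4.

\smallskip
\noindent{\it Step 1: short vectors are isotropic.} For $\lambda=(x,x')$ and $\mu=(\xi,\xi')$ in $\Lambda$, let $H(\lambda,\mu)=e\,(h(x,\xi)-h(x',\xi'))$. Its trace to $\Q$ is $[x-x',\xi]+[x',\xi-\xi']$, which is an integer. As $\Lambda$ is an $\OO_E$-module, $H$ takes values in the inverse different of $E$. We also have $|\tau_iH(\lambda,\mu)|\le\|\lambda\|\,\|\mu\|$ for all $i$. So there is $\eta>0$, depending only on $E$, such that $H(\lambda,\mu)=0$ whenever $\|\lambda\|,\|\mu\|\le\eta$.

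Given $w$, let $P$ be the $E\otimes_\Q\R$-module spanned by the vectors of $\Lambda$ of norm at most $\eta$. Then $\Lambda'=\Lambda\cap P$ is a lattice in the complex vector space $P$, and $(x,x)_1=(x',x')_1$ on $P$. Let $x'_+$ be the component of $x'$ in $w^\perp\subset V_1$. On $P$ we obtain
\begin{equation}\label{eq:half}
\|\lambda\|^2\ge|(x',x')_1|+|x'_+|^2+|(x',w)_1|^2=2\max\big(|x'_+|^2,\ |(x',w)_1|^2\big).
\end{equation}

\smallskip
\noindent{\it Step 2: a Green function.} For $\lambda=(x,x')\in\Lambda$ put
$$\rho=2\pi T|(x',w)_1|^2,\qquad Q=\|\lambda\|^2-2|(x',w)_1|^2,\qquad\gamma=e^{-\pi T\|\lambda\|^2}=e^{-\pi TQ}e^{-\rho}.$$
The number $Q$ does not depend on $w$. With $\beta(\rho)=\int_\rho^\infty e^{-s}\,ds/s$, define
$$G(w)=\sum_{\lambda\in\Lambda,\ x'\notin U,\ Q\le\eta^2}e^{-\pi TQ}\beta(\rho).$$
Through $\nu$, this defines a function on $Y'$. For $w$ in a compact set, all but finitely many terms have $\rho\ge1$, and their sum converges with all its derivatives. The function $\beta(\rho)+\log\rho$ is smooth at $0$. So each of the other terms is locally a smooth function minus a positive multiple of $\log|g|^2$, with $g$ holomorphic. Since $x'\notin U$, the function $g$ is not identically zero on $\widehat{Y'}$.

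Let $u=\Phi+\kappa G$, where $\kappa=1+C_0^2$ and $C_0$ is the constant of Lemma~\ref{lem:gauss} for $D=4dn$. By the Poincar\'e--Lelong formula, the current $i\partial\bar\partial u$ on $Y'$ is a smooth form minus an effective real divisor. We wedge it with the $(y-1)$-th power of the pulled back K\"ahler form and apply Stokes' theorem. This gives
\begin{equation}\label{eq:stokes}
\int_Y\Delta u\ge0.
\end{equation}
Here $\Delta u$ denotes the trace of the Levi form of $u$ on $T_wY$, at smooth points $w$ away from the poles.

Let $v_1,\dots,v_y$ be an orthonormal basis of $T_wY$ and put $\sigma_i=2\pi T|(x',v_i)_1|^2$. Along the holomorphic curve $s\mapsto[w+sv_i]$, the function $\rho$ equals $2\pi T|(x',w+sv_i)_1|^2/(1-|s|^2)$. At $s=0$ it therefore satisfies $\partial_s\partial_{\bar s}\rho=\rho+\sigma_i$ and $|\partial_s\rho|^2=\rho\sigma_i$. It follows that
$$\Delta e^{-\rho}=\sum_i(\rho\sigma_i-\rho-\sigma_i)\,e^{-\rho},\qquad\Delta\beta(\rho)=\sum_i(\sigma_i-1)\,e^{-\rho}.$$
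Put $p=\sum_i\big(\rho\sigma_i-\rho-\sigma_i+\kappa(\sigma_i-1)\big)$. All the $\sigma_i$ vanish when $x'\in U$, so
\begin{equation}\label{eq:laplacian}
\Delta u=\sum_{\lambda\in\Lambda}p\,\gamma+\kappa y\sum_{x'\in U}\gamma-\kappa\sum_{x'\notin U,\ Q>\eta^2}\ \sum_i(\sigma_i-1)\,\gamma.
\end{equation}

\smallskip
\noindent{\it Step 3: the contribution of $\Lambda'$.} Give $P$ the norm $|\lambda|^2=T\|\lambda\|^2$. On $P$ we can write $\rho=|\ell_a|^2$ and $\sigma_i=|\ell_{b_i}|^2$ with $a,b_i\in P$. By~\eqref{eq:half}, we have $|a|\le1$ and $\sum_i|\langle\lambda,b_i\rangle|^2\le|\lambda|^2$ for all $\lambda\in P$. In particular $|b_i|\le1$ and $\sum_i|\langle a,b_i\rangle|^2\le1$. We apply Lemma~\ref{lem:gauss}(2) to $\Lambda'$, with $\delta_i=1-\E\sigma_i$:
$$\E p\le\sum_i\Big(|\langle a,b_i\rangle|^2-1+C_0\sqrt{\delta_i}-C_0^2\delta_i\Big)\le1-y+\frac y4\le-\frac12.$$
This is where we use $y\ge2$. Thus $\sum_{\Lambda'}p\,\gamma\le-\frac12\sum_{\Lambda'}\gamma$.

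\smallskip
\noindent{\it Step 4: conclusion.} Lemma~\ref{lem:gauss}(1), applied to $\Lambda$, gives
$$\sum_{\|\lambda\|>\eta}(1+T\|\lambda\|^2)^2\,\gamma\ll e^{-\pi T\eta^2/4}\,\Phi.$$
This bounds the sums of $\gamma$ and of $|p|\gamma$ over $\Lambda-\Lambda'$, as well as the last sum in~\eqref{eq:laplacian}. So we can fix $T$ such that
$$\Delta u\le-\tfrac14\Phi+\kappa y\sum_{x'\in U}\gamma.$$
By~\eqref{eq:separation}, the sum of $e^{-\pi T\|x\|_z^2}$ over any coset of $L$ is $\ll1$. Again by~\eqref{eq:separation}, the points of $L^\vee\cap U$ are at mutual distance $\gg q^{-1/(2d)}$ in a space of real dimension $2d\dim U$. Hence $\sum_{x'\in U}\gamma\ll q^{\dim U}$. We integrate over $Y$ and use~\eqref{eq:stokes}.\epf

\noindent{\it Proof of Theorem~\ref{th:generation}.} Let $\mathfrak c_1,\dots,\mathfrak c_r$ be integral ideals representing the narrow class group of $F$, and put $\n_0=l_0l_1\mathfrak c_1\cdots\mathfrak c_r$ for a large integer $l_1$. If $\n\subset\n_0$, one of the integral ideals $\n(l_0\mathfrak c_i)^{-1}$ has a totally positive generator $t$. Then $\Gamma(\n)\subset\Gamma(l_0t)$ and $q\asymp\Nn$. Moreover $q\ge l_1^d$, so Proposition~\ref{prop:kernel} applies.

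Let $U$ be as above. At each point of $Y$ there is a unit vector of $TX_\Gamma$ on which all elements of $\Omega$ vanish. We choose a sequence $v_1,v_2,\dots$ of such vectors, and lift them to vectors at points $z_1,z_2,\dots$ of $B$. Once $v_1,\dots,v_l$ are chosen, Proposition~\ref{prop:mean} provides $w\in Y$ with $\sum_{i\le l}\Phi_{1/\pi}(z_i,w)\ll l\,q^{\dim U}$. We take $v_{l+1}$ at this point $w$. By Proposition~\ref{prop:kernel},
$$\sum_{i\le l}|\K(v_i,v_{l+1})|^2\le l\,\epsilon,\qquad\text{where }\epsilon\asymp q^{\dim U-m-1}.$$
Consider the Hermitian matrix $M=(\K(v_i,v_k))_{i,k\le l}$. The Cauchy--Schwarz inequality for its eigenvalues gives
$${\rm rank}\,M\ge\frac{(\Tr M)^2}{\Tr M^2}\ge\frac{l^2/4}{4l+l^2\epsilon}.$$
On the other hand, the columns of $M$ are obtained by evaluating holomorphic $1$-forms of $X_\Gamma$ at $v_1,\dots,v_l$. This evaluation map vanishes on $\Omega$, so ${\rm rank}\,M\le{\rm codim}\,\Omega$. Letting $l\to\infty$, we obtain ${\rm codim}\,\Omega\ge1/(4\epsilon)$.\epf

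\subsection{The first Betti number}

The exponent in the next proposition is due to Marshall~\cite{marshall} for $m=2$, and to Marshall and Shin~\cite{ms} for levels composed of split primes. We need all levels, so we include a proof.

\begin{prop}\label{prop:betti}
For every nonzero ideal $\n$ one has $b_1(\Gamma(\n))\ll\Nn^{m+1}$.
\end{prop}

\pf Replacing $\n$ by a fixed multiple of it can only increase $b_1$. So we may assume that the principal congruence subgroup $K$ of level $\n$ of ${\rm U}(V)(\A_{F,f})$ is sufficiently small, and that its intersection with ${\rm U}(V,h)$ is $\Gamma(\n)$. Let ${\rm Sh}_K$ be the associated Shimura variety. Let $\mathscr C=E^1\backslash\A_{E,f}^1$, where the exponent denotes elements of norm one. The components of ${\rm Sh}_K$ are indexed by $\mathscr C/\det K$, a finite group whose order we call $\pi_0$. The stabilizer of $L$ permutes them in a bounded number of orbits of equal size, and one component is $X_{\Gamma(\n)}$. Hence $b_1(\Gamma(\n))\ll b_1({\rm Sh}_K)/\pi_0$.

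As $n\ge3$, Liu's theorem~\cite[Prop.~4.13, see also Th.~1.1]{liu} states that $H^1({\rm Sh}_K,\C)$ is a direct sum of spaces $\omega(\mu,\varepsilon,\chi)^K$, in which each triple occurs at most once. Here:
\begin{itemize}
\item $\mu$ is a conjugate symplectic Hecke character of $E$ of weight one, so that $\mu_\infty$ takes finitely many values;
\item $\varepsilon=(\varepsilon_v)$ is a family of invertible trace zero elements of the $E_v$ modulo norms, almost all represented by units;
\item $\chi$ is a character of $\mathscr C$.
\end{itemize}
The local factor $\omega(\mu_v,\varepsilon_v,\chi_v)$ is the largest quotient with central character $\chi_v$ of the Weil representation of ${\rm U}(V_v)$, for the symplectic form $\Tr(\varepsilon_vh)$ and the splitting defined by $\mu_v$.

Fix one character $\mu$ for each archimedean component. Passing to the other characters with that component twists the Weil representation by $\theta\circ\det$, for distinct characters $\theta$ of $\mathscr C$. Let $K^1=\prod_vK_v(\n)$. The space $\omega(\mu,\varepsilon,\chi)^{K^1}$ splits into characters of $K/K^1=\det K$, and each of them is cancelled by at most $\pi_0$ characters $\theta$. Also, $\chi$ is determined by its restriction to the maximal compact subgroup of $\A^1_{E,f}$, up to a bounded number of choices. It therefore suffices to show that $\prod_vm_v\ll\Nn^n$, where
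$$m_v=\sum_{\varepsilon_v}\ \sum_{\chi^0}\ \max_{\chi_v\text{ extending }\chi^0}\dim\omega(\mu_v,\varepsilon_v,\chi_v)^{K_v(\n)}$$
and $\chi^0$ runs through the characters of the maximal compact subgroup of $E_v^1$. Let $p_v$ be the norm of $\p$ and let $k$ be the exponent of $\p$ in $\n$. We show that $m_v\le C_v\,p_v^{kn}$, with $C_v$ independent of $k$ and equal to $1+p_v^{-n}$ for almost all $v$. This is enough, as $\prod_vC_v$ converges.

Suppose that $v$ splits. Restricted to ${\rm SL}_n(F_v)$, the local factor is a space of homogeneous locally constant functions on $F_v^n-\{0\}$~\cite[App.~D]{liu}. Distinct $\chi^0$ give distinct characters of homogeneity on the units. So $m_v$ is at most the number of orbits of $K_v(\n)$ on the primitive vectors of an invariant lattice. This number is $O_v(p_v^{kn})$, and it is at most $p_v^{kn}$ when $L_v$ is unimodular.

Suppose that $v$ does not split. Then $E_v^1$ is compact, so $m_v$ is the sum of the dimensions of the $K_v(\n)$-invariants in the two full Weil representations given by the two classes $\varepsilon=\varepsilon_v$. Let $\psi_v$ be the additive character used to define them. Since $n\ge3$, the space $V_v$ has a basis $x_1,\dots,x_n$ of isotropic vectors of $L_v$. For $s\in\p^k\OO_{E_v}$ of trace zero, the transvection $x\mapsto x+s\,h(x,x_i)x_i$ lies in $K_v(\n)$. In the mixed model attached to $x_i$~\cite[Ch.~2]{mvw}, vectors are functions of $\xi\in E_v$. The operator $W_v(ax_i)$ is multiplication by $\psi_v(\Tr(\varepsilon a\bar\xi))$, and the transvection acts by multiplication by $\psi_v(\pm\varepsilon s\xi\bar\xi)$. An invariant vector is thus supported on the fractional ideal where the latter functions all equal $1$. So it is fixed by $W_v(\mathfrak ax_i)$, where $\mathfrak a$ is the dual ideal, which does not depend on $i$. For the normalized absolute value of $E_v$, the support satisfies $|\xi|\ll_vp_v^k|\varepsilon|^{-1/2}$, and hence $|\mathfrak a|\,|\varepsilon|^{1/2}\gg_vp_v^{-k}$.

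Let $M=\sum_i\mathfrak ax_i$. The operators $W_v(x)$, $x\in M$, act by scalars on the invariants. So either there are no nonzero invariants, or $M\subset M^\vee$ and their dimension is at most $[M^\vee:M]^{1/2}$. In both cases the dimension is at most $1/{\rm vol}(M)$ for the self-dual measure, and
$${\rm vol}(M)\asymp_v\big(|\mathfrak a|\,|\varepsilon|^{1/2}\big)^n\gg_vp_v^{-kn}.$$
For almost all $v$, the extension and $\psi_v$ are unramified, $L_v$ is unimodular, and we can take for $(x_i)$ a basis of $L_v$. Then ${\rm vol}(M)=(|\mathfrak a|\,|\varepsilon|^{1/2})^n$. If $\varepsilon$ has valuation $r$, then $\mathfrak a$ has valuation $\lfloor(r+k)/2\rfloor-r$. The two classes $\varepsilon_v$ correspond to the two parities of $r$, and they give ${\rm vol}(M)=p_v^{-kn}$ and ${\rm vol}(M)=p_v^{-(k-1)n}$. Thus $m_v\le(1+p_v^{-n})p_v^{kn}$.\epf

\subsection{Conclusion of the proofs}

Let $\n\subset\n_0$ and let $\Gamma<\Gamma(\n)$ have finite index. Every nonzero class $\chi\in H^1(\Gamma,\R)$ is the real part of a unique holomorphic $1$-form on the Albanese torus $A$ of $X_\Gamma$. Let $A_\chi$ be the largest subtorus on which this form vanishes. The form descends to $A/A_\chi$, where it vanishes on no subtorus of positive dimension. The class $\chi$ lies in the rational subspace $H^1(A/A_\chi,\R)$, of codimension $2\dim A_\chi$. There are only countably many rational subspaces.

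Let $R_\chi$ be the set where the map $\psi_\chi:X_\Gamma\to A/A_\chi$ is not an immersion. The holomorphic $1$-forms pulled back from $A/A_\chi$ form a subspace of codimension $\dim A_\chi$, which generates the cotangent space at no point of $R_\chi$. By Theorem~\ref{th:generation}, every irreducible subvariety $Y\subset R_\chi$ of dimension at least $2$ lies in the image of some $B_U$ with
\begin{equation}\label{eq:final}
\dim A_\chi\ge C_1^{-1}\Nn^{m+1-\dim U}.
\end{equation}
Taking $\Omega=0$ and $Y=X_\Gamma$ in the same theorem, we also get $b_1(\Gamma)\ge C_1^{-1}\Nn^{m+1}$. Below we always have $2c\le m-1$, so that $m-c\ge2$.

\medskip
\noindent{\it Proof of Theorem~\ref{th:even}.} The first assertion is Proposition~\ref{prop:obstruction}. For the converse, suppose that $\dim A_\chi<C_1^{-1}\Nn^{m+2-c}$ and that $\chi$ vanishes on no $\Gamma_U$ with $\dim U=c$. By~\eqref{eq:final}, an irreducible subvariety of $R_\chi$ of dimension at least $m-c$ lies in the image of some $B_U$ with $\dim U\ge c$. It is therefore equal to that image, and $\dim U=c$. In particular $R_\chi$ has codimension at least $c$. An irreducible subvariety of codimension $c$ on which $\psi_\chi$ is constant would lie in $R_\chi$. It would thus be such an image, and $\chi$ would vanish on $\Gamma_U$. So there is none, and Theorem~\ref{th:lefschetz}(2) gives $[\chi]\in\Sigma^{2c}(\Gamma)$.\epf

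\noindent{\it Proof of Theorem~\ref{th:main}.} Let $c=\lfloor j/2\rfloor$, so that $e_j=m+1-c$. If $\dim A_\chi<C_1^{-1}\Nn^{e_j}$, then~\eqref{eq:final} shows that $R_\chi$ has codimension at least $c+1$. Since $j\le2c+1$, Theorem~\ref{th:lefschetz}(1) gives $[\chi]\in\Sigma^j(\Gamma)$. Together with Corollary~\ref{cor:baire} and the obstruction to ${\rm FP}_m(\Q)$ recalled in the introduction, this proves the first item. It also proves the lower bound in the second, after enlarging $C$ and making $\n_0$ deep enough.

For the upper bound, fix a positive subspace $U$ of dimension $c$, and put $V'=U^\perp$ and $L'=L\cap V'$. Choose an integer $l\ge1$ with $lL\subset L'\oplus(L\cap U)$. Extension by the identity on $U$ embeds the principal congruence subgroup $\Gamma'(l\n)$ attached to $(V',h,L')$ into $\Gamma(\n)_U$. The image has finite index, since both groups act properly and cocompactly on $B_U$. Proposition~\ref{prop:betti}, applied to $V'$, yields
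\begin{equation}\label{eq:upper}
s_c(\Gamma(\n))\le b_1(\Gamma(\n)_U)\le b_1(\Gamma'(l\n))\ll\Nn^{m+1-c}.
\end{equation}
Moreover $r_j\le r_{2c}\le s_c$. This is Proposition~\ref{prop:obstruction} if $c\ge1$, and it is clear if $c=0$ since $s_0=b_1$. The second item follows.

Now let $j=2c$. By~\eqref{eq:upper}, after making $\n_0$ deeper we have $s_c(\Gamma(\n))\le C_1^{-1}\Nn^{m+2-c}$. By the proof of Theorem~\ref{th:even}, a class outside $\Sigma^{2c}(\Gamma(\n))$ lies either in a rational subspace of at least this last codimension, or in the kernel of the restriction to some $\Gamma(\n)_U$ with $\dim U=c$. All these subspaces have codimension at least $s_c(\Gamma(\n))$. Corollary~\ref{cor:baire} gives $r_{2c}(\Gamma(\n))\ge s_c(\Gamma(\n))$, and hence equality.\epf

\noindent{\it Proof of Corollary~\ref{cor:lengths}.} For $2c=m$ this is contained in Theorem~\ref{th:main}(1). Let $2c\le m-1$ and let $U$ be as in~\eqref{eq:upper}. The classes vanishing on $\Gamma(\n)_U$ form a rational subspace $\mathscr N\subset H^1(\Gamma(\n),\R)$ of codimension $\ll\Nn^{m+1-c}$. If $\n_0$ is deep enough, $\mathscr N$ is nonzero and lies in no subspace of codimension at least $C^{-1}\Nn^{m+2-c}$. By Theorem~\ref{th:main}(1) with $j=2c-1$ and Baire's theorem, the sphere of $\mathscr N$ meets the open set $\Sigma^{2c-1}\cap-\Sigma^{2c-1}$. It therefore meets it at a rational point $[\chi]$. By Theorem~\ref{th:renz} and Proposition~\ref{prop:obstruction}, the kernel of $\chi$ is of type $\F_{2c-1}$ and not of type $\F_{2c}$.

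If $m\ge3$, take $c=1$. The restriction of $\chi$ to any finite index subgroup $\Gamma$ then has a kernel which is not finitely presented. So $\Sigma^2(\Gamma)\neq S(\Gamma)$, and the last two assertions follow from Theorem~\ref{th:renz}.\epf

\begin{thebibliography}{99}\small

\bibitem{af} A.~Andreotti and T.~Frankel, {\it The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).

\bibitem{banaszczyk} W.~Banaszczyk, {\it New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993).

\bibitem{bns} R.~Bieri, W.~Neumann and R.~Strebel, {\it A geometric invariant of discrete groups}, Invent. Math. 90 (1987).

\bibitem{br} R.~Bieri and B.~Renz, {\it Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. 63 (1988).

\bibitem{bw} A.~Borel and N.~Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

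\bibitem{delzant} T.~Delzant, {\it L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010).

\bibitem{emm} A.~Eskin, G.~Margulis and S.~Mozes, {\it Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{eyssidieux} P.~Eyssidieux, {\it Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices}, preprint, 2018.

\bibitem{folland} G.~Folland, {\it Harmonic analysis in phase space}, Princeton Univ. Press, 1989.

\bibitem{gr} S.~Gelbart and J.~Rogawski, {\it $L$-functions and Fourier--Jacobi coefficients for the unitary group ${\rm U}(3)$}, Invent. Math. 105 (1991).

\bibitem{gm} M.~Goresky and R.~MacPherson, {\it Stratified Morse theory}, Springer, 1988.

\bibitem{kazhdan} D.~Kazhdan, {\it Some applications of the Weil representation}, J. Analyse Math. 32 (1977).

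\bibitem{kli} R.~Kropholler and C.~Llosa Isenrich, {\it Finitely presented kernels of homomorphisms from hyperbolic groups onto free abelian groups}, arXiv:2309.03794.

\bibitem{kudla} S.~Kudla, {\it Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).

\bibitem{liu} Y.~Liu, {\it Fourier--Jacobi cycles and arithmetic relative trace formula} (with an appendix by C.~Li and Y.~Zhu), Camb. J. Math. 9 (2021), arXiv:2102.11518.

\bibitem{limp} C.~Llosa Isenrich, B.~Martelli and P.~Py, {\it Hyperbolic groups containing subgroups of type $\F_3$ not $\F_4$}, arXiv:2112.06531.

\bibitem{lip} C.~Llosa Isenrich and P.~Py, {\it Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024), arXiv:2204.05788.

\bibitem{lip2} C.~Llosa Isenrich and P.~Py, {\it Groups with exotic finiteness properties from complex Morse theory}, arXiv:2310.04073.

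\bibitem{marshall} S.~Marshall, {\it Endoscopy and cohomology growth on ${\rm U}(3)$}, Compos. Math. 150 (2014).

\bibitem{ms} S.~Marshall and S.~W.~Shin, {\it Endoscopy and cohomology of ${\rm U}(n,1)$}, arXiv:1804.05047.

\bibitem{mvw} C.~M\oe glin, M.-F.~Vign\'eras and J.-L.~Waldspurger, {\it Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem{renz} B.~Renz, {\it Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, thesis, Frankfurt, 1988.

\bibitem{simpson} C.~Simpson, {\it Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compos. Math. 87 (1993).

\bibitem{stover} M.~Stover, {\it Cusp and $b_1$ growth for ball quotients and maps onto $\Z$ with finitely generated kernel}, arXiv:1506.06126.

\bibitem{weil} A.~Weil, {\it Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).

\end{thebibliography}

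\end{document}
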